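\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{assums}[thm]{Assumptions}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\Var}{Var}

\title{The Lasso and Gordon's inequality for random matrices\\ with an arbitrary variance profile}
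\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study penalized least squares for a design matrix with independent, centered entries of arbitrary variances. For a class of convex penalties containing the Lasso, we show that the distribution of the estimator is determined by the unique solution of a nonlinear vector Dyson equation. The entries need not be Gaussian, and band or sparse matrices of any diverging width or degree are allowed. The main tool is an extension of Gordon's min--max inequality to all such matrices.
\end{abstract}

\section{Introduction}

The minimizer of a convex function built from a large random matrix often behaves like a vector with independent coordinates, whose laws are given by a \emph{self-consistent equation}. The basic example is penalized least squares. Given an $m\times n$ matrix $X$ and noisy observations $y$ of $X\beta$, one estimates $\beta\in\R^n$ by
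\begin{equation}\label{eq:estimator}
\hat\beta\in\argmin_{x\in\R^n}\Big\{\frac12\norm{y-Xx}_2^2+\sum_{j=1}^n\rho_j(x_j)\Big\}.
\end{equation}
The choice $\rho_j(x)=\lambda\abs x$ is the \emph{Lasso}. For i.i.d.\ Gaussian entries and $m$ proportional to $n$, Bayati and Montanari \cite{BM} identified its limiting distribution in terms of two scalar equations. The same equations can be derived from Gordon's min--max inequality \cite{Gordon} and its converse for convex problems \cite{Stojnic,TOH,MM}. This method also covers i.i.d.\ Gaussian rows with a general covariance \cite{CMW}, and its predictions for i.i.d.\ entries are universal \cite{OT,HS}.

For heterogeneous samples, band matrices or the spatially coupled designs of compressed sensing \cite{DJM}, the variances $s_{ij}:=\E x_{ij}^2$ depend on both indices. The two scalar equations are then replaced by a system for two vectors $\chi,q\in[0,\infty)^n$. With the \emph{variance profile} $S=(s_{ij})$ and the noise variance $\nu^2$, we set
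\begin{equation}\label{eq:ab}
d:=\frac1{1+S\chi},\qquad p:=(\nu^2+Sq)\,d^2,\qquad b:=S^td,\qquad a:=S^tp .
\end{equation}
Products and functions of vectors are always taken entrywise. For independent standard Gaussian variables $Z_1,\dots,Z_n$, let
\begin{equation}\label{eq:V}
V_j:=\argmin_{v\in\R}\Big\{\rho_j(\beta_j+v)+\frac{b_j}{2}v^2-\sqrt{a_j}\,Z_jv\Big\}.
\end{equation}
The \emph{nonlinear Dyson equation} is
\begin{equation}\label{eq:Dyson}
q_j=\E V_j^2,\qquad \sqrt{a_j}\,\chi_j=\E Z_jV_j\qquad\text{for all }j\in[n]:=\{1,\dots,n\}.
\end{equation}
For the ridge penalty $\rho_j(x)=\lambda x^2/2$, its second half reads $1/\chi=\lambda+S^t(1+S\chi)^{-1}$. This is the vector Dyson equation for the resolvent of the Gram matrix $X^tX$ at $-\lambda$ \cite{Girko,AEK}.

Bao, Han and Xu \cite{BHX} determined the law of the ridge estimator for Gaussian entries with $s_{ij}=O(1/n)$; see also \cite{HYLA} for its prediction risk. They left the corresponding formula for other penalties open, and pointed out that the existing Gaussian comparison methods do not extend to general profiles. For variances $O(1/n)$, Han \cite{Han} proved universality results for convex estimators by an argument which bypasses the self-consistent equations and does not identify the limit. State evolution for message passing algorithms is known for general profiles \cite{Hachem,BHX}. To deduce the law of $\hat\beta$ from it, one still has to solve the fixed point equation and show that the algorithm reaches the minimizer. On the side of comparison inequalities, Akhtiamov et al.\ \cite{ABGVH} treat matrices consisting of blocks of identically distributed Gaussian rows; see \cite{Matrix} for matrix variables and a fixed number of blocks. The auxiliary problem in \cite{ABGVH} contains one Gaussian vector in $\R^n$ per block. When all rows have different laws, it is no simpler than the original problem.

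In this paper, we prove that \eqref{eq:Dyson} has a unique solution and that $\hat\beta-\beta$ is asymptotically distributed like $V$, in the sense of macroscopic observables. The penalties need be neither smooth nor strongly convex. The profile needs no block structure, regularity or irreducibility. Apart from a normalization of its row and column sums, we only require the entries of $X$ to have size at most $W^{-1/2}$, where $W\to\infty$ arbitrarily slowly compared with $n$. The result is new already for the Lasso with Gaussian entries of variance $O(1/n)$.

The main ingredient is a version of Gordon's inequality for an arbitrary profile. The classical inequality replaces $\scalar{u}{Xv}$ by $\norm v_2\scalar gu-\norm u_2\scalar hv$ with Gaussian vectors $g$ and $h$. We replace the two Euclidean norms by the vectors of \emph{local norms} $\sqrt{Sv^2}$ and $\sqrt{S^tu^2}$. The resulting process does not satisfy Gordon's covariance conditions. However, the local norms take only $e^{o(m+n)}$ essentially different values, and the conditions hold approximately on each cell of a partition of this size. The idea of exploiting such a low complexity is familiar from mean-field spin systems \cite{BasakMukherjee}.

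The inequality applies to vectors with bounded coordinates, whereas for the Lasso we only know a priori that $\norm{\hat\beta}_1=O(n)$. If $W$ is small, a sparse set of columns can be nearly linearly dependent, so the usual restricted eigenvalue bounds are not available. We therefore project out the columns on which $\hat\beta$ is large. The truncation level is chosen by a pigeonhole argument, which makes the entropy of this set of columns small enough for a union bound.

\section{Main results}

\subsection{The min--max inequality}

\begin{assums}\label{as:A}
Let $X=(x_{ij})$ be a real $m\times n$ matrix with independent, centered entries and variance profile $S$. We set $N:=m+n$ and assume the following for some $W\ge16$ and $\mu\ge1$.
\begin{enumerate}
\item[\textbf{(A1)}] All row sums and column sums of $S$ are at most $1$, and $s_{ij}\le1/W$ for all $i,j$.
\item[\textbf{(A2)}] We have $\E\big[x_{ij}^4e^{\sqrt W\abs{x_{ij}}}\big]\le\mu s_{ij}/W$ for all $i,j$.
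\end{enumerate}
\end{assums}

Given \textbf{(A1)}, condition \textbf{(A2)} holds if the variables $x_{ij}/\sqrt{s_{ij}}$ are uniformly sub-Gaussian. It also holds if $\abs{x_{ij}}\le W^{-1/2}$, which includes sparse random sign matrices with about $W$ nonzero entries per row and column.

Let $\cU\subset\R^m$ and $\cV\subset\R^n$ be nonempty bounded sets, and let $\psi\colon\cU\to\R$ and $f\colon\cV\to\R$ be bounded functions. With independent standard Gaussian vectors $g\in\R^m$ and $h\in\R^n$, we define
\begin{align}
\Phi&:=\inf_{v\in\cV}\sup_{u\in\cU}\big[\scalar u{Xv}+f(v)-\psi(u)\big],\label{eq:Phi}\\
\varphi&:=\inf_{v\in\cV}\sup_{u\in\cU}\Big[\sum_i\sqrt{(Sv^2)_i}\,g_iu_i-\sum_j\sqrt{(S^tu^2)_j}\,h_jv_j+f(v)-\psi(u)\Big].\label{eq:phi}
\end{align}

\begin{thm}[Gordon's inequality for a variance profile]\label{thm:gordon}
Assume \textbf{(A1)} and \textbf{(A2)}, and let $\cU\subset[-1,1]^m$ and $\cV\subset[-1,1]^n$. There is a constant $C$, depending only on $\mu$, such that the following hold.
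\begin{enumerate}[(i)]
\item We have $\E\Phi\ge\E\varphi-CNW^{-1/20}$.
\item If $\cU,\cV$ are compact and convex and $f,\psi$ are continuous and convex, then $\abs{\E\Phi-\E\varphi}\le CNW^{-1/20}$.
\end{enumerate}
\end{thm}

Part (i) requires no convexity. This is what allows us to locate minimizers, in addition to computing optimal values.

\subsection{Distribution of penalized least squares estimators}

\begin{assums}\label{as:B}
In addition to \textbf{(A1)} and \textbf{(A2)}, we assume the following for some $\kappa,\alpha\in(0,1]$ and $B,\nu>0$.
\begin{enumerate}
\item[\textbf{(B1)}] All column sums of $S$ are at least $\kappa$, and $m\le n/\kappa$.
\item[\textbf{(B2)}] The vector $\beta\in[-B,B]^n$ is deterministic and $y=X\beta-\nu z$, where $z\in\R^m$ is standard Gaussian and independent of $X$.
\item[\textbf{(B3)}] Each $\rho_j\colon\R\to\R$ is even and convex with $\rho_j(0)=0$ and
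\[\alpha\min\{x^2,\abs x\}\le\rho_j(x)\le\alpha^{-1}(1+x^2)\qquad\text{for all }x\in\R.\]
\end{enumerate}
\end{assums}

Condition \textbf{(B3)} covers the Lasso, the weighted Lasso, the elastic net, the Huber penalty and $\abs x^\gamma$ for $1\le\gamma\le2$. We refer to $\mu,\kappa,\alpha,B,\nu$ as the \emph{model parameters}. They do not include $m$, $n$ or $W$.

\begin{pro}[Existence and uniqueness]\label{pro:exist}
Under Assumptions \ref{as:B}, equation \eqref{eq:Dyson} has exactly one solution $(\chi,q)\in[0,\infty)^{2n}$. There are $c,C>0$, depending only on the model parameters, such that for all $i,j$
\begin{equation}\label{eq:bounds}
\chi_j,\,q_j\le C,\qquad c\le d_i,\,p_i,\,a_j,\,b_j\le C,\qquad\abs{V_j}\le C(1+Z_j^2).
\end{equation}
\end{pro}

\begin{thm}[Distribution of the estimator]\label{thm:main}
Let Assumptions \ref{as:B} hold and let $V$ be defined by the solution of \eqref{eq:Dyson}. For every $\eps>0$ there is $W_0$, depending only on $\eps$ and the model parameters, such that the following hold for $W\ge W_0$.
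\begin{enumerate}[(i)]
\item (Observables) Let $F\colon\R^n\to\R$ satisfy $\abs{F(v)-F(v')}\le\norm{v-v'}_1$. With probability at least $1-\eps$, every minimizer in \eqref{eq:estimator} satisfies
\[\abs{F(\hat\beta-\beta)-\E F(V)}\le\eps n.\]
\item (Squared error) Suppose in addition that $W\ge\kappa n$, or that $\rho_j(x)-\alpha x^2/2$ is convex for every $j$. With probability at least $1-\eps$, every minimizer satisfies
\[\Big|\norm{\hat\beta-\beta}_2^2-\sum_{j}q_j\Big|\le\eps n.\]
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item (The Lasso) For $\rho_j(x)=\lambda\abs x$, the variable $\beta_j+V_j$ is the soft thresholding of $\beta_j+\sqrt{a_j}Z_j/b_j$ at level $\lambda/b_j$. Since $F$ may depend on $\beta$, part (i) gives the joint empirical distribution of $(\hat\beta_j,\beta_j)$ on any prescribed set of indices of size proportional to $n$. For a constant profile, \eqref{eq:Dyson} reduces to the equations of \cite{BM}.
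\item (Dense designs) The case $W\ge\kappa n$ corresponds to the variances $O(1/n)$ of \cite{BHX,Han}, with an arbitrary pattern of zeros. In this case both parts of the theorem apply to the Lasso.
\item (Scope) For the Lasso with $W=o(n)$, we obtain the $\ell^1$ error and all truncated squared errors. We do not prove convergence of the untruncated squared error in that regime. Our statements concern macroscopic observables, not individual coordinates.
\end{enumerate}
\end{rem}

\section{Comparison of min--max problems}\label{sec:comparison}

In this section, we only assume \textbf{(A1)} and \textbf{(A2)}. Both are preserved under transposition and under replacing rows or columns by zero. We use symmetrization, the contraction principle and the Sudakov--Fernique inequality in their standard forms \cite{LT}. We also use Gaussian concentration: a $\sigma$-Lipschitz function $H$ of a standard Gaussian vector satisfies $\E e^{\vartheta(H-\E H)}\le e^{\vartheta^2\sigma^2/2}$ for all $\vartheta\in\R$.

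We prove a statement that includes the noise and an exponential tail bound. Let $\nu\ge0$ and let $z$ be as in \textbf{(B2)}. We define $\Phi_\nu$ by \eqref{eq:Phi} with $Xv+\nu z$ in place of $Xv$. We define $\varphi_\nu$ by \eqref{eq:phi} with the two sums replaced by
\begin{equation}\label{eq:Y}
Y(u,v):=\sum_i\omega_i(v)\,g_iu_i-\sum_j\sqrt{(S^tu^2)_j}\,h_jv_j,\qquad\omega_i(v):=\sqrt{\nu^2+(Sv^2)_i}.
\end{equation}
Finally, let $\Gamma:=\norm X_{\infty\to2}+\nu\norm z_2$. With a vector $\epsilon$ of independent random signs, symmetrization and contraction give
\[\E\norm X_{\infty\to2}=\E\sup_{\norm u_2\le1}\sum_j\abs{(X^tu)_j}\le\sup_{\norm u_2\le1}\sum_j\sqrt{(S^tu^2)_j}+2\,\E\norm{X\epsilon}_2\le3\sqrt n .\]
Hence
\begin{equation}\label{eq:Gamma}
\E\Gamma\le(3+\nu)\sqrt N.
\end{equation}

\begin{pro}\label{pro:comparison}
Let $K\ge\max\{1,\nu\}$, $W\ge16K^4$, $\cU\subset[-K,K]^m$ and $\cV\subset[-K,K]^n$. Suppose that $\Var\scalar u{Xv+\nu z}\le\sigma^2$ on $\cU\times\cV$. There is $C_K$, depending only on $K$ and $\mu$, such that
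\begin{equation}\label{eq:mean}
\E\Phi_\nu\ge\E\varphi_\nu-C_KNW^{-1/20}
\end{equation}
and, for all $\vartheta\in(0,1]$ and $t>0$,
\begin{equation}\label{eq:tail}
\P\Big(\Phi_\nu\le\E\varphi_\nu-C_KNW^{-1/20}-\frac{\vartheta\sigma^2}2-t,\quad\Gamma\le\sqrt{WN}\Big)\le e^{-\vartheta t}.
\end{equation}
\end{pro}

\subsection{Complexity of the local norms}

\begin{lem}\label{lem:lln}
Let $\zeta_1,\dots,\zeta_n$ be independent and centered with $\E\zeta_j^2\le A^2$. Let $\phi\colon[0,1]^2\to\R$ satisfy $\phi(0)=0$ and $\abs{\phi(w)-\phi(w')}\le\norm{w-w'}_2^{1/2}$. Then
\[\E\sup_{x,x'\in[0,1]^m}\Big|\sum_j\zeta_j\,\phi\big((S^tx)_j,(S^tx')_j\big)\Big|\le CANW^{-1/4}.\]
\end{lem}

\begin{proof}
Let $\eta:=W^{-1/4}$. The function $w\mapsto\inf_{w'}[\phi(w')+\norm{w-w'}_2/\eta]$ is $\eta^{-1}$-Lipschitz and differs from $\phi$ by at most $\eta/4$. After subtracting its value at $0$, we may therefore assume that $\phi$ is $\eta^{-1}$-Lipschitz, at a cost of at most $\eta An$.

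By symmetrization, we may replace $\zeta_j$ by $\gamma_j\zeta_j$ with independent standard Gaussian $\gamma_j$, losing a constant factor. The process vanishes at $x=x'=0$, so dropping the absolute value costs a factor $2$. Conditionally on $\zeta$, the Sudakov--Fernique inequality bounds the expected supremum by that of $\eta^{-1}(\scalar{\gamma\zeta}{S^tx}+\scalar{\gamma'\zeta}{S^tx'})$, where $\gamma'$ is an independent copy of $\gamma$. Since $\sum_js_{ij}^2\le1/W$, the resulting bound is at most $2\eta^{-1}\E\norm{S(\gamma\zeta)}_1\le2\eta^{-1}AmW^{-1/2}$.
\end{proof}

The next lemma is an instance of Maurey's sampling argument \cite{Pisier}.

\begin{lem}\label{lem:sparse}
Let $\theta:=W^{-1/4}$. For every $v\in[-1,1]^n$ there is $I(v)\subset[n]$ with $\abs{I(v)}\le2\theta n$ such that $w:=\theta^{-1}\mathbf 1_{I(v)}$ satisfies
\begin{equation}\label{eq:sparse}
\norm{S(v^2-w)}_1+\sup_{u,u'\in[-1,1]^m}\Big|\sum_j(v_j^2-w_j)\sqrt{(S^tu^2)_j(S^tu'^2)_j}\Big|\le CNW^{-1/8}.
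\end{equation}
\end{lem}

\begin{proof}
Put each $j$ in $I$ independently with probability $\theta v_j^2$. The variables $v_j^2-w_j$ are independent and centered with variance at most $1/\theta$. The first term in \eqref{eq:sparse} has expectation at most $m(\theta W)^{-1/2}$. By Lemma \ref{lem:lln}, the second has expectation at most $C\theta^{-1/2}NW^{-1/4}$. Moreover, $\E\abs I\le\theta n$. By Markov's inequality, both requirements hold simultaneously with positive probability.
\end{proof}

\subsection{Interpolation and the Gaussian case}

For finite $\cU,\cV$, a function $x\colon\cU\times\cV\to\R$ and $\lambda>0$, we set
\[\mathcal M_\lambda(x):=-\frac1\lambda\log\sum_{v}\Big(\sum_ue^{\lambda x(u,v)}\Big)^{-1}.\]
This differs from $\min_v\max_ux(u,v)$ by at most $\lambda^{-1}\log(\abs\cU\abs\cV)$. The following form of Gordon's theorem with an error term is a variant of the bounds in \cite{Chatterjee05,PT}.

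\begin{lem}\label{lem:interpolation}
Let $P$ and $Q$ be centered Gaussian processes on a finite set $\cU\times\cV$, and put
\[\Delta:=\E\big(P(u,v)-P(u',v')\big)^2-\E\big(Q(u,v)-Q(u',v')\big)^2.\]
Suppose that $\Delta\le D$ for all pairs of points and that $\Delta\ge-D$ whenever $v=v'$. Then, for every deterministic function $x$,
\[\E\min_v\max_u(P+x)\ge\E\min_v\max_u(Q+x)-C\sqrt{D\log(\abs\cU\abs\cV)}.\]
\end{lem}

\begin{proof}
The gradient of $\mathcal M_\lambda$ is the probability vector $\pi(u,v)=\pi(v)\pi(u|v)$, where $\pi(u|v)\propto e^{\lambda x(u,v)}$ and $\pi(v)\propto(\sum_ue^{\lambda x(u,v)})^{-1}$. Its Hessian is
\[\lambda\big[\pi(u,v)\mathbf 1_{(u,v)=(u',v')}-2\,\pi(v)\pi(u|v)\pi(u'|v)\mathbf 1_{v=v'}+\pi(u,v)\pi(u',v')\big],\]
and the rows of this matrix sum to zero. Taking $P$ and $Q$ independent and integrating by parts, we get
\[\frac{\mathrm d}{\mathrm dt}\E\mathcal M_\lambda\big(\sqrt tP+\sqrt{1-t}\,Q+x\big)=\frac\lambda4\,\E\big[2\langle\Delta\rangle_1-\langle\Delta\rangle_2\big]\ge-\frac{3\lambda D}4 .\]
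Here $\langle\cdot\rangle_1$ is an average over pairs with $v=v'$, and $\langle\cdot\rangle_2$ is an average over all pairs. We integrate in $t$ and optimize $\lambda$.
\end{proof}

\begin{lem}\label{lem:gaussian}
The bound \eqref{eq:mean} holds if $X$ is Gaussian and $\abs\cU\abs\cV\le(2W+1)^N$.
\end{lem}

\begin{proof}
By rescaling, we may assume $K=1$. We partition $\cV$ according to the value of $I(v)$ in Lemma \ref{lem:sparse}. Fix a nonempty cell $\cV_I$ with its vector $w$. Let $\Phi_I$ and $\varphi_I$ be the two min--max values with $\cV_I$ in place of $\cV$. With an independent standard Gaussian vector $\gamma$, we define
\[P(u,v):=\scalar u{Xv+\nu z}+\sum_j\sqrt{w_j(S^tu^2)_j}\,\gamma_j .\]
We compare $P$ with $Y$ on $\cU\times\cV_I$. For two points $(u,v)$ and $(u',v')$, write $r=\nu^2+Sv^2$ and $\ell=S^tu^2$, and define $r',\ell'$ likewise. Three applications of the identity
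\[(xy-x'y')^2=(x-x')(xy^2-x'y'^2)+xx'(y-y')^2\]
give
\begin{align*}
\E\big(\scalar u{Xv+\nu z}-\scalar{u'}{Xv'+\nu z}\big)^2&=\scalar{u-u'}{ur-u'r'}+\scalar{S^t(uu')}{(v-v')^2},\\
\norm{u\sqrt r-u'\sqrt{r'}}_2^2&=\scalar{u-u'}{ur-u'r'}+\scalar{uu'}{(\sqrt r-\sqrt{r'})^2},\\
\norm{\sqrt\ell\,v-\sqrt{\ell'}\,v'}_2^2&=\scalar{\sqrt\ell-\sqrt{\ell'}}{\sqrt\ell\,v^2-\sqrt{\ell'}\,v'^2}+\scalar{\sqrt{\ell\ell'}}{(v-v')^2}.
\end{align*}
The last two lines add up to the variance of the increment of $Y$. By \eqref{eq:sparse}, the last term in the second line is at most $\norm{r-r'}_1\le CNW^{-1/8}$ in absolute value. In the first term on the right of the third line, \eqref{eq:sparse} allows us to replace both $v^2$ and $v'^2$ by $w$, with an error of the same order. Here we use $\abs{\scalar\ell{v^2-w}}\le\norm{S(v^2-w)}_1$. That term then becomes $\scalar w{(\sqrt\ell-\sqrt{\ell'})^2}$, which is exactly the contribution of $\gamma$ to the increment of $P$. Therefore
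\[\Delta=\scalar{S^t(uu')-\sqrt{\ell\ell'}}{(v-v')^2}+O(NW^{-1/8}).\]
The main term is nonpositive by the Cauchy--Schwarz inequality, and it vanishes if $v=v'$. Thus Lemma \ref{lem:interpolation} applies with $D=CNW^{-1/8}$. The term containing $\gamma$ is bounded uniformly in $u$ by $\sum_j\sqrt{w_j}\abs{\gamma_j}$, whose mean is at most $2\sqrt\theta n$. Since $\varphi_I\ge\varphi_\nu$, we obtain
\[\E\Phi_I\ge\E\varphi_\nu-CNW^{-1/16}\sqrt{\log W}.\]
There are at most $\exp(C\theta N\log W)$ cells. Each $\Phi_I$ is a $\sqrt N$-Lipschitz function of standard Gaussian variables. Gaussian concentration gives
\[\E\Phi_\nu=\E\min_I\Phi_I\ge\min_I\E\Phi_I-CN\sqrt{\theta\log W},\]
which proves the lemma.
\end{proof}

\subsection{General entries}

We apply Lindeberg's replacement method (cf.\ \cite{Chatterjee06,OT}) to an exponential moment.

\begin{proof}[Proof of Proposition \ref{pro:comparison}]
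We round the coordinates of $u$ and $v$ towards zero to multiples of $K/W$. To each rounded point we assign the infimum of $\psi$, respectively $f$, over its preimage. This does not increase the variances. It changes $\Phi_\nu$ by at most $2K^2\sqrt m\,\Gamma/W$ and $\varphi_\nu$ by at most $CK^2(\norm g_1+\norm h_1)/W$. By \eqref{eq:Gamma}, and by the restriction on $\Gamma$ in \eqref{eq:tail}, it suffices to treat the rounded sets.

Let $\lambda:=W^{1/8}$ and let $H(X)$ be the value of $\mathcal M_\lambda$ at the function $\scalar u{Xv+\nu z}+f(v)-\psi(u)$. Then $\abs{H(X)-\Phi_\nu}\le CN\lambda^{-1}\log W$. Let $X^G$ be an independent Gaussian matrix with profile $S$. Lemma \ref{lem:gaussian} and Gaussian concentration yield
\begin{equation}\label{eq:laplace}
\log\E e^{-\vartheta H(X^G)}\le-\vartheta\big(\E\varphi_\nu-C_KNW^{-1/20}\big)+\vartheta^2\sigma^2/2 .
\end{equation}

We now exchange the entries one at a time. As a function of a single entry $x$, with all other variables fixed, $H$ satisfies $\abs{H'}\le K^2$, $\abs{H''}\le C_K\lambda$ and $\abs{H'''}\le C_K\lambda^2$. Hence $T:=e^{-\vartheta H}$ satisfies
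\[\abs{T'''(x)}\le C_K\vartheta\lambda^2e^{K^2\abs x}\,T(0).\]
By \textbf{(A2)} and the Cauchy--Schwarz inequality, $\E\abs{x_{ij}}^3e^{K^2\abs{x_{ij}}}\le Cs_{ij}W^{-1/2}$. The same bound holds for $x_{ij}^G$. Jensen's inequality gives $\E T(x^G_{ij})\ge T(0)/e$. Since the first two moments of $x_{ij}$ and $x^G_{ij}$ agree, Taylor's formula implies
\[\E T(x_{ij})\le\big(1+C_K\vartheta W^{-1/4}s_{ij}\big)\,\E T(x_{ij}^G).\]
The product of these factors over all entries is at most $\exp(C_K\vartheta NW^{-1/4})$. Therefore \eqref{eq:laplace} also holds for $X$, with a larger $C_K$. Markov's inequality gives \eqref{eq:tail}. Jensen's inequality and $\vartheta\downarrow0$ give \eqref{eq:mean}.
\end{proof}

\section{The nonlinear Dyson equation}

From now on, Assumptions \ref{as:B} are in force. We write $\rho(x):=\sum_j\rho_j(x_j)$ for $x\in\R^n$.

\begin{convention}
The constants $c,C>0$ depend only on the model parameters. The symbol $o(1)$ stands for a quantity tending to zero as $W\to\infty$, uniformly over all models with the same model parameters, while auxiliary constants such as $K$, $k_0$ and $\eps$ are fixed. We write $o(n)$ for $n\cdot o(1)$.
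\end{convention}

By \textbf{(A1)} and \textbf{(B1)}, we have $m\ge\kappa W$ and $n\ge\kappa^2W$. In particular, $\sqrt n=o(n)$.

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Proposition \ref{pro:exist}]
Let $\Lambda:=\nu^2+B^2$. We consider the compact convex set
\[\mathcal K:=\{(\chi,q)\colon 0\le\chi_j\le C_*,\ 0\le q_j\le B^2+\Lambda\chi_j\text{ for all }j\},\]
where $C_*$ is chosen below. Let $(\chi,q)\in\mathcal K$, define $V$ by \eqref{eq:ab} and \eqref{eq:V}, and put $\tilde\chi_j:=\E Z_jV_j/\sqrt{a_j}$ and $\tilde q_j:=\E V_j^2$. We claim that $(\tilde\chi,\tilde q)\in\mathcal K$.

We have $\nu^2d^2\le p\le\Lambda d$. As the column sums of $S$ lie in $[\kappa,1]$, this implies
\begin{equation}\label{eq:ratio}
0<b\le1,\qquad\nu^2b^2\le a\le\Lambda b .
\end{equation}
We fix $j$ and drop it from the notation. The variable $x:=\beta+V$ satisfies $\xi-bx\in\partial\rho(x)$, where $\xi:=b\beta+\sqrt aZ$. By convexity and \textbf{(B3)},
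\begin{equation}\label{eq:subgradient}
\abs\xi\ge b\abs x+\alpha\min\{\abs x,1\}.
\end{equation}
Using $\sqrt a\abs Z-\alpha\le aZ^2/(4\alpha)$ and \eqref{eq:ratio}, we deduce
\begin{equation}\label{eq:xbound}
\max\{\abs x,1\}\le1+B+\Lambda Z^2/(4\alpha).
\end{equation}
From \eqref{eq:subgradient} we also get $\abs x\le\alpha^{-1}\abs\xi\max\{\abs x,1\}$, while \eqref{eq:ratio} gives $\abs\xi\le\sqrt a\,(B/\nu+\abs Z)$. Hence
\[\tilde\chi=\frac{\E Zx}{\sqrt a}\le\frac1\alpha\,\E\Big[\abs Z\Big(\frac B\nu+\abs Z\Big)\Big(1+B+\frac{\Lambda Z^2}{4\alpha}\Big)\Big]=:C_* .\]
As a function of $\xi$, the minimizer $x$ is odd, nondecreasing and $b^{-1}$-Lipschitz. Integration by parts shows $\tilde\chi=\E x'(\xi)\ge0$. The Gaussian Poincar\'e inequality then gives
\[\Var V\le a\,\E x'(\xi)^2\le\frac ab\,\tilde\chi\le\Lambda\tilde\chi.\]
For fixed $a$ and $b$, the mean $\E x$ is an odd, nondecreasing and $1$-Lipschitz function of $\beta$. Thus $\abs{\E V}\le B$, and $\tilde q\le B^2+\Lambda\tilde\chi$. This proves the claim.

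The map $(\chi,q)\mapsto(\tilde\chi,\tilde q)$ is continuous on $\mathcal K$, so it has a fixed point by Brouwer's theorem. For this fixed point, \eqref{eq:bounds} follows from the definition of $\mathcal K$, \eqref{eq:ab}, \textbf{(B1)} and \eqref{eq:xbound}.

We turn to uniqueness. For $w\in[0,\infty)^m$ and square-integrable functions $\tilde V_j$ of $Z_j$, we define
\[L(\tilde V,w):=\sum_i\Big[w_i\sqrt{\nu^2+(S\,\E\tilde V^2)_i}-\frac{w_i^2}2\Big]-\sum_j\sqrt{(S^tw^2)_j}\;\E Z_j\tilde V_j+\E\rho(\beta+\tilde V).\]
Let $(\chi,q)$ be any nonnegative solution. The function $L(\cdot,\sqrt p)$ is strictly convex, because $\nu>0$, $p>0$ and $S$ has no zero column. At $V$, the gradient of its first sum is $bV$. Hence \eqref{eq:V} shows that $V$ is its unique minimizer. The function $L(V,\cdot)$ is strictly concave, because $\E Z_jV_j\ge0$. Its gradient at $\sqrt p$ is $\sqrt{\nu^2+Sq}-\sqrt p\,(1+S\chi)=0$, so $\sqrt p$ is its unique maximizer. If a second solution gives rise to $V'$ and $p'$, then
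\[L(V,\sqrt p)\ge L(V,\sqrt{p'})\ge L(V',\sqrt{p'})\ge L(V',\sqrt p)\ge L(V,\sqrt p).\]
Therefore $p=p'$ and $V=V'$, and the two solutions agree by \eqref{eq:Dyson}.
\end{proof}

Since $\scalar a\chi=\scalar p{S\chi}$, the saddle value is
\begin{equation}\label{eq:Lstar}
L_*:=L(V,\sqrt p)=\frac12\sum_ip_i+\E\rho(\beta+V)\in[0,Cn].
\end{equation}

\subsection{Stability}

In the rest of the paper, we take $Z=h$ in \eqref{eq:V}. For $v\in\R^n$, we define
\[\cL(v):=\sum_i\Big[\sqrt{p_i}\,\omega_i(v)-\frac{p_i}2\Big]-\sum_j\sqrt{a_j}\,h_jv_j+\rho(\beta+v).\]
The next lemma shows that $\cL$ grows away from $V$. The curvature comes from the noise, so none is required of the penalty. Such local stability estimates were used for constant profiles in \cite{MM}.

\begin{lem}\label{lem:stability}
There is $\eps_0\in(0,\alpha/2]$, depending only on the model parameters, with the following property. For $K\ge1$ and $0<\eps\le\eps_0$, there is a random variable $\cE\ge0$ with $\E\cE=o(n)$ such that
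\[\cL(v)\ge L_*+\eps\norm{v-V}_1-C\eps^2n-\cE\qquad\text{for all }v\in[-K,K]^n.\]
\end{lem}

\begin{proof}
Let $e_i:=\abs{(SV^2-Sq)_i}$. By independence, \eqref{eq:bounds} and \textbf{(A1)}, we have $\E e_i^2\le C/W$. Together with the independence of the coordinates of $V$, this gives $\E\abs{\cL(V)-L_*}=o(n)$.

We set $D_i:=(S(v-V)^2)_i^{1/2}$ and
\[Q_i:=\omega_i(v)-\omega_i(V)-\scalar{\nabla\omega_i(V)}{v-V}=\omega_i(v)-\frac{\nu^2+(S(vV))_i}{\omega_i(V)}.\]
By the Cauchy--Schwarz inequality, $\omega_i(v)^2\omega_i(V)^2-(\nu^2+(S(vV))_i)^2\ge\nu^2D_i^2$. As $\omega_i(v)\le\omega_i(V)+D_i$, it follows that
\[Q_i\ge\frac{\nu^2D_i^2}{2\,\omega_i(V)^2(\omega_i(V)+D_i)}.\]
If $e_i\le1$, then $\omega_i(V)\le C$ and hence $Q_i\ge c\min\{D_i,D_i^2\}$. If $e_i>1$, then $Q_i\ge0$ and $D_i\le K+\omega_i(V)\le CKe_i$. For sufficiently small $\eps_0$, both cases give
\[\sqrt{p_i}\,Q_i\ge\frac\eps\kappa D_i-C\eps^2-CKe_i.\]
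Moreover, $\sum_iD_i\ge\sum_i(S\abs{v-V})_i\ge\kappa\norm{v-V}_1$.

The gradient of $\sum_i\sqrt{p_i}\,\omega_i$ at $V$ is $\tilde bV$, where $\tilde b:=S^t(\sqrt p/\omega(V))$. Since $d=\sqrt p/\sqrt{\nu^2+Sq}$, we have $\abs{\tilde b-b}\le CS^te$. By \eqref{eq:V}, the vector $-bV$ is a subgradient at $V$ of the remaining part of $\cL$. Using $\norm S_{2\to2}\le1$, we conclude that
\[\cL(v)-\cL(V)\ge\eps\norm{v-V}_1-C\eps^2n-CK\norm e_1-C\norm e_2\,\big\lVert\abs V(K+\abs V)\big\rVert_2 .\]
The last two terms do not depend on $v$ and have expectation $o(n)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:gordon} and Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:gordon}]
This proof uses only Section \ref{sec:comparison}. Part (i) is \eqref{eq:mean} with $K=1$ and $\nu=0$. In the setting of (ii), the minimax theorem gives
\[-\Phi=\inf_u\sup_v\big[\scalar v{-X^tu}+\psi(u)-f(v)\big].\]
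We apply (i) to $-X^t$ and use the symmetry of $g$ and $h$. This yields
\[\E\Phi\le\E\sup_u\inf_v\big[Y(u,v)+f(v)-\psi(u)\big]+CNW^{-1/20}\le\E\varphi+CNW^{-1/20},\]
where $Y$ is given by \eqref{eq:Y} with $\nu=0$.
\end{proof}

In the variable $v=x-\beta$, the objective in \eqref{eq:estimator} is
\[\cC(v):=\frac12\norm{Xv+\nu z}_2^2+\rho(\beta+v).\]
We prove a lower bound on $\cC$ and a matching upper bound on its minimum. In both proofs, we separate large and small coordinates and take a union bound over the positions of the large ones, a device also used in \cite{OT}. The event $\{\norm z_2^2\le2m,\ \Gamma\le\sqrt{WN}\}$ has probability $1-o(1)$, and we intersect all events with it.

\begin{lem}[Lower bound]\label{lem:lower}
Let $F$ be as in Theorem \ref{thm:main}~(i) and let $0<\eps\le\eps_0$. With probability $1-o(1)$, uniformly in $F$, every $v\in\R^n$ with $\cC(v)\le\cC(0)$ satisfies
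\[\cC(v)\ge L_*+\eps\abs{F(v)-\E F(V)}-C\eps^2n .\]
\end{lem}

\begin{proof}
Let $f(v):=\rho(\beta+v)-\eps\abs{F(v)-\E F(V)}$. By \textbf{(B3)} and $\eps\le\alpha/2$, we have $f\ge-Cn$. We fix a large integer $k_0$.

\emph{Step 1: Choice of the truncation level.} If $\cC(v)\le\cC(0)$, then $\norm v_1\le C_0n$ by \textbf{(B3)}, where $C_0$ depends only on the model parameters. For every $x\in\R$, we have $\sum_{k\in\mathbb Z}2^{-k}\min\{x^2,4^k\}\le4\abs x$. Hence there is $K=2^k$ with $k_0\le k<2k_0$ such that
\[\sum_j\min\{v_j^2,K^2\}\le\delta Kn,\qquad\delta:=4C_0/k_0 .\]
Put $R^2:=\delta K$ and $s:=\delta/K$. For large $k_0$, we have $R\ge1$. Let $J:=\{j\colon\abs{v_j}>K\}$ and $v^\flat:=v\mathbf 1_{J^c}$. Then $\abs J\le sn$, and $v^\flat$ belongs to
\[\cV:=\{v'\in[-K,K]^n\colon v'_j=0\text{ for }j\in J,\ \norm{v'}_2\le R\sqrt n\}.\]
For $j\in J$ and large $k_0$, \textbf{(B3)} gives $\rho_j(\beta_j+v_j)-\rho_j(\beta_j)\ge\eps\abs{v_j}$. Thus $f(v)\ge f(v^\flat)$.

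\emph{Step 2: Removal of the columns in $J$.} Let $\Pi$ be the orthogonal projection onto the span of the columns of $X$ with index in $J$. We set $M:=k_0^2K$ and $\sigma^2:=\sqrt{k_0}\,R^2n$. Let $\cU$ be the set of $u\in[-M,M]^m$ with
\begin{equation}\label{eq:Uset}
\norm{\Pi u}_2\le\frac{\sqrt n}{k_0K},\qquad\nu^2\norm u_2^2+\sup_{v'\in\cV}\scalar{u^2}{Sv'^2}\le\sigma^2 .
\end{equation}
Let $\Phi_\nu$ and $\varphi_\nu$ be defined with these sets, the function $f$ and $\psi(u)=\norm u_2^2/2$. Since $(1-\Pi)Xv=(1-\Pi)Xv^\flat$, every $u\in\cU$ satisfies
\[\frac12\norm{Xv+\nu z}_2^2\ge\scalar u{(1-\Pi)(Xv^\flat+\nu z)}-\psi(u)\ge\scalar u{Xv^\flat+\nu z}-\psi(u)-\frac{\sqrt n\,\Gamma}{k_0}.\]
Consequently,
\begin{equation}\label{eq:reduction}
\cC(v)-\eps\abs{F(v)-\E F(V)}\ge\Phi_\nu-\sqrt n\,\Gamma/k_0 .
\end{equation}
The right-hand side depends on $v$ only through $K$ and $J$.

\emph{Step 3: The auxiliary problem.} We fix $K$ and a deterministic set $J$ with $\abs J\le sn$, and we condition on the columns in $J$. Then $\Pi$ and $\cU$ are deterministic. Let $U:=\sqrt p\,g$, and let $u$ be obtained by clipping the coordinates of $(1-\Pi)U$ to $[-M,M]$. The variable $(\Pi U)_i$ is Gaussian with variance at most $C\Pi_{ii}$, and clipping moves a number $x$ by at most $x^2/M$. Therefore
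\begin{equation}\label{eq:trial}
\E\sum_i(1+g_i^2)(u_i-U_i)^2\le C(s+M^{-2})n\le Csn,\qquad\E\norm{\Pi u}_2\le C\sqrt n/M .
\end{equation}
We have $u^2\le2U^2+2(\Pi U)^2$ and $\E\norm{S^tU^2-a}_1=o(n)$. Hence the left-hand side of the second condition in \eqref{eq:Uset} has expectation at most $CR^2n+CK^2sn+o(n)\le CR^2n+o(n)$. By Markov's inequality,
\[\P(u\notin\cU)\le Ck_0^{-1/2}+o(1).\]

For $v'\in\cV$, we have $\norm{\omega(v')}_2+\norm{v'}_2\le CR\sqrt n$. Also, $\abs{\sqrt{S^tu^2}-\sqrt{S^tU^2}}\le\sqrt{S^t(u-U)^2}$, and $h$ is independent of $g$. The Cauchy--Schwarz inequality and \eqref{eq:trial} thus give
\[\E\sup_{v'\in\cV}\abs{Y(u,v')-Y(U,v')}\le CR\sqrt s\,n=C\delta n.\]
Furthermore, $\psi(u)\le\psi(U)$. We apply Lemma \ref{lem:lln} to the transposed profile, with $\zeta_i=\sqrt{p_i}(g_i^2-1)$ and $\phi(w)=K^{-1}(\sqrt{\nu^2+K^2w_1}-\nu)$. Together with $\E\norm{S^tU^2-a}_1=o(n)$, this shows
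\[\E\sup_{v'\in\cV}\abs{Y(U,v')-\psi(U)+\rho(\beta+v')-\cL(v')}=o(n).\]
By the Efron--Stein inequality, $\Var F(V)\le Cn$. On the event $u\in\cU$, we bound $\varphi_\nu$ from below by using this $u$ and Lemma \ref{lem:stability}. On the complement, we use $0\in\cU$ and $f\ge-Cn$. We obtain
\begin{equation}\label{eq:auxlower}
\E\varphi_\nu\ge L_*-C\big(\eps^2+k_0^{-1/2}\big)n-o(n),
\end{equation}
uniformly in $J$ and $\Pi$.

\emph{Step 4: The union bound.} Conditionally on the columns in $J$, we apply \eqref{eq:tail} with box size $M$ to the matrix in which these columns are replaced by zero. This replacement changes neither $\Phi_\nu$ nor $\varphi_\nu$, and it does not increase $\Gamma$. We choose $\vartheta:=k_0^{-3/4}R^{-2}$ and $t:=k_0^{-1/8}n$, so that $\vartheta\sigma^2=k_0^{-1/4}n$. By \eqref{eq:auxlower},
\begin{equation}\label{eq:Philower}
\Phi_\nu\ge L_*-C\big(\eps^2+k_0^{-1/8}\big)n-o(n)
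\end{equation}
outside an event of probability at most $\exp(-k_0^{-7/8}n/R^2)$. The logarithm of the number of sets $J$ is at most
\[sn\log\frac es=\frac{\delta^2n}{R^2}\log\frac{eK}\delta\le\frac{Cn}{k_0R^2}.\]
For large $k_0$, the bound \eqref{eq:Philower} therefore holds for all $K$ and $J$ with probability $1-o(1)$. By \eqref{eq:Gamma}, we have $\Gamma\le\sqrt{k_0n}$ with probability at least $1-Ck_0^{-1/2}$. For every sufficiently large $k_0\ge\eps^{-16}$, \eqref{eq:reduction} now gives the asserted inequality with probability at least $1-Ck_0^{-1/2}-o(1)$. As $k_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem}[Upper bound]\label{lem:upper}
Let $K$ be sufficiently large and let $v^\circ$ minimize $\cC$ on $[-K,K]^n$. With probability at least $1-C/K-o(1)$, we have $\cC(v^\circ)\le L_*+Cn/K^4$.
\end{lem}

\begin{proof}
\emph{Step 1: Removal of rows.} Let $u^\circ:=Xv^\circ+\nu z$. The optimality condition for $v^\circ$ gives
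\[\cC(v^\circ)=\min_{v\in[-K,K]^n}G(u^\circ,v),\qquad G(u,v):=\scalar u{Xv+\nu z}-\frac12\norm u_2^2+\rho(\beta+v).\]
By \eqref{eq:Gamma}, we have $\norm{u^\circ}_2\le K\Gamma\le K^2\sqrt n$ with probability at least $1-C/K$. Let $M:=K^{13}$. On this event, $I:=\{i\colon\abs{u_i^\circ}>M\}$ has at most $K^{-22}n$ elements. We define
\begin{gather*}
\cU:=\{u\in[-M,M]^m\colon\norm u_2\le K^2\sqrt n\},\qquad\cU_I:=\{u\in\cU\colon u_i=0\text{ for }i\in I\},\\
\cV_I:=\Big\{v\in[-K,K]^n\colon\sum_{i\in I}(Xv+\nu z)_i^2\le n/K^5\Big\}.
\end{gather*}
For $v\in\cV_I$, the rows in $I$ contribute at most $n/K^5$ to $G(u^\circ,v)$. Hence
\begin{equation}\label{eq:Psi}
\cC(v^\circ)\le\Psi_I+n/K^5,\qquad\Psi_I:=\sup_{u\in\cU_I}\inf_{v\in\cV_I}G(u,v).
\end{equation}
Fix a deterministic set $I$, and condition on $z$ and the rows in $I$. If $\cV_I$ is nonempty, then $-\Psi_I$ has the form \eqref{eq:Phi} for the matrix $-X^t$, with the rows of $X$ in $I$ replaced by zero. Here the term containing $z$ is part of the deterministic cost. The auxiliary value has the law of $-\Psi_I'$, where $\Psi_I':=\sup_{u\in\cU_I}\inf_{v\in\cV_I}G'(u,v)$ and
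\[G'(u,v):=\scalar u{\sqrt{Sv^2}\,g+\nu z}-\scalar{\sqrt{S^tu^2}}{hv}-\frac12\norm u_2^2+\rho(\beta+v).\]

\emph{Step 2: The auxiliary problem.} Let $\bar V$ be obtained by clipping the coordinates of $V$ to $[-K,K]$. We set $\Xi:=\sup_{u\in\cU}G'(u,\bar V)\ge0$, which does not depend on $I$ or $X$. By \eqref{eq:bounds}, the moments of $V_j-\bar V_j$ decay faster than any power of $K$. Let $T:=\sqrt{Sq}\,g+\nu z$. We use $\E\norm{SV^2-Sq}_1=o(n)$, and Lemma \ref{lem:lln} with $\zeta_j=h_jV_j-\sqrt{a_j}\chi_j$. Up to an error whose supremum over $\cU$ has expectation at most $Cn/K^5+o(n)$, we find that $G'(u,\bar V)$ equals
\begin{equation}\label{eq:Gprime}
\scalar uT-\scalar{\sqrt{S^tu^2}}{\sqrt a\,\chi}-\frac12\norm u_2^2+\E\rho(\beta+V).
\end{equation}
The vector $U:=dT$ has independent centered Gaussian coordinates with variances $p_i$. By the Cauchy--Schwarz inequality,
\[\sqrt{S^tu^2}\,\sqrt a\ge S^t(uU)-M\big|\sqrt{S^tU^2}-\sqrt a\big|.\]
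The $\ell^1$ norm of the last term has expectation $o(n)$. Since $T-(S\chi)U=U$, the first three terms of \eqref{eq:Gprime} are at most $\scalar uU-\norm u_2^2/2\le\norm U_2^2/2$, up to an error of this order. In view of \eqref{eq:Lstar},
\begin{equation}\label{eq:Xi}
\E(\Xi-L_*)_+\le Cn/K^5+o(n).
\end{equation}

Next, let $A_i:=\E_h(X\bar V+\nu z)_i^2+\nu^2z_i^2$, where $\E_h$ is the expectation over $h$. This variable depends only on $z_i$ and the $i$th row of $X$. By \textbf{(A2)} and \eqref{eq:bounds}, $\E A_i^2\le C$. Together with \eqref{eq:Xi}, this shows that
\[\sum_iA_i^2\le Kn\qquad\text{and}\qquad\E[\Xi\,|\,z]\le L_*+n/K^4\]
with probability at least $1-C/K-o(1)$. On this event, every $I$ with $\abs I\le K^{-22}n$ satisfies
\begin{equation}\label{eq:goodI}
\sum_{i\in I}A_i\le n/K^{10},\qquad\E[\Xi\,|\,z]\le L_*+n/K^4,\qquad\norm z_2^2\le2m .
\end{equation}
The conditions \eqref{eq:goodI} depend only on $z$ and the rows in $I$. They imply that $0\in\cV_I$, and that $\bar V\notin\cV_I$ has conditional probability at most $K^{-5}$. We use $v=\bar V$ when it lies in $\cV_I$, and $v=0$ otherwise. Since $\sup_uG'(u,0)\le Cn$, we get $\E_{g,h}\Psi_I'\le L_*+Cn/K^4$.

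\emph{Step 3: The union bound.} We apply \eqref{eq:tail} without noise term, with box size $M$, $\sigma^2=K^6n$, $\vartheta=K^{-11}$ and $t=n/K^5$. The probability that \eqref{eq:goodI} holds and $\Psi_I>L_*+Cn/K^4+o(n)$ is at most $\exp(-K^{-16}n)$. There are at most $\exp(CK^{-22}n\log K)$ sets $I$. A union bound and \eqref{eq:Psi} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be large. We combine Lemma \ref{lem:upper} with Lemma \ref{lem:lower}, used with parameter $K^{-2}$. Note that $\cC(v^\circ)\le\cC(0)$. For each $F$ as in (i), with probability at least $1-C/K-o(1)$, we obtain
\begin{equation}\label{eq:final}
\abs{F(v)-\E F(V)}\le\frac{Cn}{K^2}\quad\text{and}\quad\cC(v^\circ)-\cC(v)\le\frac{Cn}{K^4}\qquad\text{whenever }\cC(v)\le\cC(v^\circ).
\end{equation}
This applies to $\hat v:=\hat\beta-\beta$ for every minimizer $\hat\beta$. Choosing first $K$ and then $W_0$ proves (i).

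For (ii), let $\phi$ be the convex $C^1$ function which equals $x^2$ for $\abs x\le K+1$ and is affine on each of the two remaining half-lines. We use \eqref{eq:final} with $F(v)=(2K+2)^{-1}\sum_j\phi(v_j)$. Taking $v=v^\circ$ and recalling \eqref{eq:bounds}, we get
\[\Big|\norm{v^\circ}_2^2-\sum_jq_j\Big|\le Cn/K.\]
It remains to show that $w:=\hat v-v^\circ$ satisfies $\norm w_2\le K^{-1/4}\sqrt n$. If the penalties are strongly convex, this follows from $\alpha\norm w_2^2/2\le\cC(v^\circ)-\cC(\hat v)$ and \eqref{eq:final}.

Now let $W\ge\kappa n$. Since $\hat v$ minimizes $\cC$, we have
\begin{equation}\label{eq:Xw}
\norm{Xw}_2^2\le2\big(\cC(v^\circ)-\cC(\hat v)\big)\le Cn/K^4 .
\end{equation}
By convexity, \eqref{eq:final} applies to $v^\circ$, to $\hat v$ and to their midpoint. For $\abs x\le K$, the expression $\phi(x)+\phi(x+t)-2\phi(x+t/2)$ equals $t^2/2$ if $\abs t\le1$, and it does not decrease as $t$ moves away from $0$. Hence $\sum_j\min\{w_j^2,1\}\le Cn/K$, which implies
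\[\norm w_1\le CK^{-1/2}\sqrt n\,\big(\sqrt n+\norm w_2\big).\]
Suppose that $\norm w_2>K^{-1/4}\sqrt n$. Then $w/\norm w_2$ lies in
\[\mathcal T:=\{x\in\R^n\colon\norm x_2=1,\ \norm x_1\le\tau\sqrt n\},\qquad\tau:=CK^{-1/4}.\]

We show that $X$ is bounded below on $\mathcal T$. For $x\in\mathcal T$, the variance $r_i:=(Sx^2)_i$ of $(Xx)_i$ is at most $1/W$, and $\E(Xx)_i^4\le Cr_i/W$ by \textbf{(A2)}. H\"older's inequality gives $\E\abs{(Xx)_i}\ge cr_i\sqrt W$. Summing over $i$, we get $\E\norm{Xx}_1\ge c\sqrt n$. With a vector $\epsilon$ of independent random signs, symmetrization and contraction yield
\[\E\sup_{x\in\mathcal T}\big|\norm{Xx}_1-\E\norm{Xx}_1\big|\le4\,\E\sup_{x\in\mathcal T}\abs{\scalar{X^t\epsilon}x}\le C\sqrt{\tau n}.\]
In the last step, we split the coordinates of $X^t\epsilon$ at the level $\tau^{-1/2}$ and used that their fourth moments are bounded. Thus, with probability at least $1-C\sqrt\tau$, we have $\norm{Xx}_2\ge\norm{Xx}_1/\sqrt m\ge c$ for all $x\in\mathcal T$. For large $K$, this contradicts \eqref{eq:Xw}. Hence $\norm w_2\le K^{-1/4}\sqrt n$, and (ii) follows by choosing $K$ and then $W_0$.
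\end{proof}

\end{document}
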